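\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calP}{\mathcal P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cdot}{\,\cdot\,}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}

\title[Hodge-Riemann relations with arbitrary reference bodies]{Mixed Hodge-Riemann relations for valuations with arbitrary reference bodies}
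\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mixed Hodge-Riemann relations for valuations were proved in co-degree one by Kotrbat\'y and Wannerer, and in all degrees by Bernig, Kotrbat\'y, and Wannerer, for reference bodies with smooth boundary and positive curvature. An example of van Handel shows that they fail for general convex bodies. We prove that they hold in all degrees, with their equality case and without any regularity assumption, provided the valuation is built from Minkowski summands of a dilate of the body that defines primitivity. The other reference bodies are arbitrary. We also prove the corresponding injective hard Lefschetz theorem. For smooth valuations, these results replace smoothness and positive curvature by $C^{1,1}$ regularity of the boundary. The proof embeds the algebra generated by finitely many convex bodies into the $L^2$-cohomology of a complete K\"ahler manifold.
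\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}

Fixing some arguments of the mixed volume produces a translation-invariant valuation, and Minkowski addition induces a multiplication of such valuations, the convolution of A.~Bernig and J.H.G.~Fu \cite{BF}. In this algebra the Aleksandrov-Fenchel inequality is a Hodge-Riemann relation of degree one. Relations of higher degree were first found by P.~McMullen \cite{Mc}, for strongly isomorphic simple polytopes.

J.~Kotrbat\'y \cite{Ko} conjectured that smooth valuations satisfy the hard Lefschetz theorem and the Hodge-Riemann relations with respect to reference bodies of class $C^\infty_+$, that is, with smooth boundary and positive Gauss curvature. Kotrbat\'y and T.~Wannerer proved this in co-degree one \cite{KW}, together with a dual statement for the product of S.~Alesker \cite{Al}, and later in all degrees for Euclidean balls \cite{KW2}. The full conjecture is a theorem of Bernig, Kotrbat\'y, and Wannerer \cite{BKW}.

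In degree one the inequality passes to all convex bodies by approximation. Its equality cases are the subject of a recent preprint of G.~Xiong and D.~Zou \cite{XZ}; see \cite{BO,Wr} for other extensions in this degree. In higher degree, approximation destroys primitivity, and R.~van Handel \cite{vH} showed that the inequalities are in fact false for general bodies. This raises the question, discussed in \cite{vH,BKW}, of which classes of bodies satisfy them. For polytopes one can draw on finite-dimensional Hodge theory, notably on K.~Karu's theorem \cite{Ka} and on results about nef classes \cite{CKS,Ca,AHL,Hu,LZ}. For reference bodies of class $C^\infty_+$ one has the elliptic theory of \cite{BKW}. Neither method applies to a general convex body.

\subsection{Main results}

We show that the polytopal and the smooth inequalities are cases of one theorem, whose hypothesis concerns Minkowski summands and not regularity.

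Convex bodies are non-empty compact convex subsets of $\RR^n$, and $D^n$ is the Euclidean unit ball. We write $A\preceq C$ if $A+A'=\lambda C$ for some convex body $A'$ and some $\lambda>0$. Let $\calM^k$ be the complex span of the valuations
\[
V(\Cdot[n-k],A_1,\dots,A_k)
\]
with arbitrary convex bodies $A_i$, and let $\calM^k(C)$ be the span of those with $A_1,\dots,A_k\preceq C$. The convolution $*\colon\calM^k\times\calM^l\to\calM^{k+l}$ is recalled in Section~\ref{s:prelim}. The elements of $\calM^n$ are constants.

\begin{theorem}\label{t:main}
Let $0\le k\le n/2$ and $m=n-2k$. Let $C_0,\dots,C_m\subset\RR^n$ be convex bodies and put $\psi_i=V(\Cdot[n-1],C_i)$.
\begin{enumerate}
\item Injective hard Lefschetz theorem: If $C_1,\dots,C_m$ have non-empty interior, then the map
\[
\phi\mapsto\phi*\psi_1*\dots*\psi_m
\]
is injective on $\calM^k(C_1)\cap\dots\cap\calM^k(C_m)$.
\item Hodge-Riemann relations: Let $C_0$ have non-empty interior and let $C_1,\dots,C_m$ be arbitrary. If $\phi\in\calM^k(C_0)$ satisfies $\phi*\psi_0*\dots*\psi_m=0$, then
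\[
(-1)^k\,\overline\phi*\phi*\psi_1*\dots*\psi_m\ge0,
\]
with equality if and only if $\phi*\psi_1*\dots*\psi_m=0$.
\item For $k\ge1$, the inequality in \textup{(b)} remains true if the space $\calM^k(C_0)$ is enlarged to the span of $\calM^1*\calM^{k-1}(C_0)$.
\end{enumerate}
\end{theorem}

Item (c) allows one of the $k$ bodies in each term of $\phi$ to be arbitrary. For $k=1$ it is the Aleksandrov-Fenchel inequality. Two arbitrary bodies cannot be allowed, and the summand condition in (a) cannot be dropped (Example~\ref{e:sharp}).

Two strongly isomorphic polytopes satisfy $A\preceq C$, and so do two bodies of class $C^\infty_+$. Theorem~\ref{t:main} therefore contains McMullen's inequalities and those of \cite{BKW}, and its proof uses neither. A convex body $C$ has $C^{1,1}$ boundary precisely when $D^n\preceq C$, that is, when it is an outer parallel body of some convex body. For the space $\Val^\infty_{n-k}$ of smooth $(n-k)$-homogeneous valuations we obtain the following.

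\begin{corollary}\label{c:smooth}
If $C_0,\dots,C_m$ have $C^{1,1}$ boundary, then convolution with $\psi_1*\dots*\psi_m$ is injective on $\Val^\infty_{n-k}$. Moreover, every non-zero $\phi\in\Val^\infty_{n-k}$ with $\phi*\psi_0*\dots*\psi_m=0$ satisfies
\[
(-1)^k\,\overline\phi*\phi*\psi_1*\dots*\psi_m>0.
\]
\end{corollary}

These bodies may have flat pieces, and the Hessians of their support functions may be singular measures.

As in \cite{KW}, there is a dual statement for the Alesker product. For $\phi\in\Val_k^\infty$ put $(\sigma\phi)(A)=(-1)^k\phi(-A)$. Products with non-smooth factors are defined by approximation in Section~\ref{s:product}.

\begin{theorem}\label{t:product}
Let $0\le k\le n/2$ and $m=n-2k$. Let $\calC_0,\dots,\calC_m$ be $(n-1)$-tuples of centrally symmetric convex bodies and put $\psi_i=V(\Cdot,\calC_i)$.
\begin{enumerate}
\item If the bodies in $\calC_1,\dots,\calC_m$ have $C^{1,1}$ boundary, then $\phi\mapsto\phi\cdot\psi_1\cdots\psi_m$ is injective on $\Val_k^\infty$.
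\item If the bodies in $\calC_0$ have $C^{1,1}$ boundary and $\phi\in\Val_k^\infty$ satisfies $\phi\cdot\psi_0\cdots\psi_m=0$, then $\overline{\sigma\phi}\cdot\phi\cdot\psi_1\cdots\psi_m\ge0$, with equality if and only if $\phi\cdot\psi_1\cdots\psi_m=0$.
\end{enumerate}
\end{theorem}

We do not reprove the surjectivity of the Lefschetz map established in \cite{BKW} for bodies of class $C^\infty_+$. It has no direct counterpart here: if $C$ is the sum of four generic segments in $\RR^3$, then $\dim\calM^1(C)=4$ and $\dim\calM^2(C)=6$. Bijectivity does hold in a larger space, and this fact underlies the results above. Let $S=\RR[x_1,\dots,x_N]$, and let $\calP\subset S$ be the cone of linear forms all of whose coefficients are positive.

\begin{definition}\label{d:module}
A \emph{Lefschetz module of degree $e$} is a graded $S$-module $M=\bigoplus_{k=0}^eM^k$ with a symmetric bilinear form $Q$ having the following properties. Each $M^k$ is a real Banach space, and $Q$ and the operators $x_i$ are continuous. The $x_i$ are $Q$-symmetric, and $Q(M^k,M^l)=0$ unless $k+l=e$. Finally, for $0\le k\le e/2$ and $c_0,\dots,c_{e-2k}\in\calP$,
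\begin{enumerate}
\item the map $c_1\cdots c_{e-2k}\colon M^k\to M^{e-k}$ is bijective;
\item $(-1)^kQ(v,c_1\cdots c_{e-2k}v)>0$ for all non-zero $v\in M^k$ with $c_0\cdots c_{e-2k}v=0$.
\end{enumerate}
\end{definition}

Given convex bodies $K_1,\dots,K_N$, we associate with $P\in S$ the valuation
\begin{equation}\label{e:phiP}
\phi_P(A)=P(\partial_t)\vol(A+t_1K_1+\dots+t_NK_N)\big|_{t=0}.
\end{equation}

\begin{theorem}\label{t:module}
Let $K_1,\dots,K_{N-1}$ be arbitrary convex bodies and let $K_N=D^n$. There is a Lefschetz module $M$ of degree $n$, with $M^0$ spanned by a vector $\one$, such that for homogeneous $P\in S$
\begin{enumerate}
\item $Q(\one,P\one)=\phi_P$ if $\deg P=n$;
\item $P\one=0$ if and only if $\phi_P=0$.
\end{enumerate}
\end{theorem}

The module is a space of $L^2$-cohomology classes on $\CC^n/i\mathbb Z^n$. The representation of convex bodies by K\"ahler forms on this manifold is due to M.~Gromov \cite{Gr}. The mixed Hodge theory we use there goes back to V.A.~Timorin \cite{Ti} and to T.-C.~Dinh and V.-A.~Nguy\^en \cite{DN}. We take it in the form given by X.~Wang \cite{Wa}, who applied it to the Aleksandrov-Fenchel inequality. The new point is item (b). It depends on choosing the logarithmic Laplace transform as K\"ahler potential, whose self-concordance is familiar from convex optimization \cite{BE}.

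To deduce Theorem~\ref{t:main} we must pass to the boundary of $\calP$. In finite dimensions the tools for this are W.~Schmid's norm estimates \cite{Sd}, the descent lemma of E.~Cattani, A.~Kaplan, and Schmid \cite{CKS,Ca}, and the decomposition theorem of O.~Amini, J.~Huh, and M.~Larson \cite{AHL}. Sections~\ref{s:norms} and~\ref{s:main} provide elementary substitutes, with constants independent of the dimension of the module. Section~\ref{s:geom} gives consequences for mixed volumes. One of them extends the top-heaviness of real vector configurations, proved by Huh and B.~Wang \cite{HW}, from segments to arbitrary convex bodies.

\section{Preliminaries}\label{s:prelim}

Our reference for convex geometry is \cite{Sr}. The letter $\kappa$ denotes positive constants that may change from line to line.

\subsection{Valuation theory}

\subsubsection{Convolution}
For $P=x_{i_1}\cdots x_{i_k}$ with $k\le n$, formula \eqref{e:phiP} gives
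\[
\phi_P=\frac{n!}{(n-k)!}\,V(\Cdot[n-k],K_{i_1},\dots,K_{i_k}).
\]
Since $\phi_{PR}(A)=R(\partial_t)\phi_P(A+\sum t_iK_i)|_{t=0}$, the valuation $\phi_{PR}$ depends on $P$ only through $\phi_P$, and likewise for $R$. Hence $\phi_P*\phi_R=\phi_{PR}$ defines a commutative and associative product on $\bigoplus_k\calM^k$; compare \cite{DX}. For bodies of class $C^\infty_+$ it is the convolution of \cite{BF}.

\subsubsection{Smooth valuations}
By a result of J.~Knoerr \cite{Kn} and van Handel, see also \cite[Section~2]{BKW}, every smooth valuation is a finite linear combination of mixed volumes with bodies of class $C^\infty_+$. Such bodies satisfy $A\preceq D^n$, and $\preceq$ is transitive. Therefore
\begin{equation}\label{e:smooth}
\Val^\infty_{n-k}\subset\calM^k(C)\qquad\text{if }D^n\preceq C.
\end{equation}

\subsubsection{Alesker-Fourier transform}
The transform $\FF\colon\Val_k^\infty\to\Val^\infty_{n-k}$ of \cite{AlF} is bijective, carries the product to the convolution, and sends $\vol$ to $1$. It commutes with complex conjugation on even valuations and anticommutes with it on odd ones \cite[Lemma~6.1]{Ko}. Thus
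\begin{equation}\label{e:conj}
\FF(\overline{\sigma\phi})=(-1)^k\,\overline{\FF\phi},\qquad\phi\in\Val_k^\infty.
\end{equation}

\subsection{Convex functions}

\subsubsection{Currents}
Let $X=\CC^n/i\mathbb Z^n$, with coordinates $u+i\theta$. We call a form on $X$ invariant if it is invariant under translations in $\theta$, and we regard functions of $u\in\RR^n$ as functions on $X$. Then $dd^cv=\sum\partial_a\partial_bv\,du_a\wedge d\theta_b$.

Finite convex functions of $u$ are continuous and plurisubharmonic. For such functions the rule $dd^cv\wedge\Theta=dd^c(v\Theta)$ defines positive closed currents $dd^cv_1\wedge\dots\wedge dd^cv_k$. They are symmetric and additive in the $v_i$, and continuous under locally uniform convergence \cite{BT}. The projection of $(dd^cv)^n/n!$ to $\RR^n$ is the Monge-Amp\`ere measure $\MA(v)(U)=\vol(\partial v(U))$.

Let $h_A$ denote the support function of $A$. If $v$ is convex and $v(tu)/t\to h_A(u)$ as $t\to\infty$, then $\partial v(\RR^n)$ lies between the relative interior of $A$ and $A$. So $\MA(v)$ has mass $\vol(A)$. By polarization, for $n$ such pairs $(v_i,A_i)$,
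\begin{equation}\label{e:gromov}
\int_Xdd^cv_1\wedge\dots\wedge dd^cv_n=n!\,V(A_1,\dots,A_n).
\end{equation}

\subsubsection{Log-concave measures}
Affine images of log-concave probability measures are log-concave. By Borell's lemma \cite{Bo}, a log-concave real random variable $Z$ satisfies
\begin{equation}\label{e:borell}
\mathbb E|Z|^p\le\kappa_p(\mathbb E|Z|)^p,\qquad p\ge1,
\end{equation}
where $\kappa_p$ depends only on $p$.

\subsection{Hodge theory}

We need the following two results.

\begin{theorem}[Timorin \cite{Ti}]\label{t:timorin}
Let $j=p+q\le n$, let $\beta_0,\dots,\beta_{n-j}$ be positive $(1,1)$-forms on the vector space $\CC^n$, and put $\Theta=\beta_1\wedge\dots\wedge\beta_{n-j}$. Multiplication by $\Theta$ is a bijection from $j$-forms to $(2n-j)$-forms. The Hermitian form $i^{p-q}(-1)^{j(j-1)/2}\alpha\wedge\overline\alpha\wedge\Theta$ is positive definite on the $(p,q)$-forms with $\alpha\wedge\beta_0\wedge\Theta=0$.
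\end{theorem}

\begin{theorem}[Chernoff \cite{Ch}]\label{t:chernoff}
Consider a symmetric first-order differential operator on a Hermitian vector bundle over a complete Riemannian manifold. If its principal symbol is uniformly bounded on unit covectors, then all its powers are essentially self-adjoint on $C_c^\infty$.
\end{theorem}

\section{Proof of Theorem~\ref{t:module}}

In this section the constants do not depend on the point $u\in\RR^n$.

\subsection{The metric}

Let $\lambda_i$ be the uniform probability measure on $K_i$, taken in its affine hull. Put
\[
F_i(u)=\log\int e^{\langle u,y\rangle}\,d\lambda_i(y),\qquad F=\sum_iF_i,\qquad h_i=h_{K_i},\qquad h=\sum_ih_i.
\]
The $F_i$ are smooth and convex, $F_i\le h_i$, and $F_i(tu)/t\to h_i(u)$. Because $K_N=D^n$, the formula $|v|_u^2=\nabla^2F(u)(v,v)$ defines a Euclidean norm. We use the same notation for the induced norms of tensors, and we set
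\[
U(u,\varrho)=\{w:|w-u|_u<\varrho\},\qquad E(u)=\langle u,\nabla F(u)\rangle-F(u).
\]

\begin{lemma}\label{l:metric}
There is $\varrho>0$ such that for all $u\in\RR^n$ and $w\in U(u,4\varrho)$ the following hold.
\begin{enumerate}
\item $|\nabla^pF(u)|_u\le\kappa_p$ for $p\ge2$, and $\frac12|v|_u\le|v|_w\le2|v|_u$ for all $v$.
\item $0\le h(w)-\langle\nabla F(u),w\rangle\le\kappa$.
\item $|\nabla E(u)|_u+|\nabla^2E(u)|_u\le\kappa$ and $0\le h_i-F_i\le E+\kappa$. Moreover, $E(u)\to\infty$ as $|u|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_i$ be a random vector with the log-concave law $e^{\langle u,y\rangle-F_i(u)}d\lambda_i(y)$. Then $\nabla^pF_i(u)(v,\dots,v)$ is the $p$-th cumulant of $\langle v,Y_i\rangle$. For $p\ge2$ this is a polynomial in the centered moments, so by \eqref{e:borell} its modulus is at most $\kappa_p|v|_u^p$. Summing over $i$ and polarizing gives the first part of (a).

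Along $w_t=u+t(w-u)$, the function $f(t)=|w-u|_{w_t}$ consequently satisfies $|f'|\le\kappa f^2$, and $|\frac d{dt}\log|v|_{w_t}|\le\kappa f(t)$ for $v\ne0$. For small $\varrho$ we get $f\le8\varrho$ on $[0,1]$, and the second part of (a) follows.

Next we use an estimate known from \cite{KV}. Choose $y_0\in K_i$ with $\langle u,y_0\rangle=h_i(u)$. The function $t^{\dim K_i}e^{F_i(tu)-th_i(u)}$ is proportional to the integral of $e^{\langle u,y\rangle}$ over $t(K_i-y_0)$, and hence is non-decreasing in $t>0$. Its logarithmic derivative at $t=1$ gives
\begin{equation}\label{e:gap}
0\le h_i(u)-\langle u,\nabla F_i(u)\rangle\le n.
\end{equation}
The middle term is the mean of the non-negative log-concave variable $h_i(u)-\langle u,Y_i\rangle$. By \eqref{e:borell} the variance of this variable is bounded, so
\begin{equation}\label{e:euler}
|u|_u\le\kappa.
\end{equation}

The lower bound in (b) holds because $\nabla F_i(u)\in K_i$. By \eqref{e:gap} and \eqref{e:euler} at $w$, together with (a),
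\[
h(w)-\langle\nabla F(u),w\rangle\le nN+\langle\nabla F(w)-\nabla F(u),w\rangle\le nN+\kappa|w-u|_u|w|_w\le\kappa.
\]

Finally, $\nabla E=\nabla^2F(u,\Cdot)$ and $\nabla^2E=\nabla^2F+\nabla^3F(u,\Cdot,\Cdot)$ are bounded by (a) and \eqref{e:euler}. By \eqref{e:gap}, $0\le h_i-F_i\le h-F\le E+nN$. For the ball we have $h_N-F_N\to\infty$ at infinity, which completes the proof of (c).
\end{proof}

Put $\omega_i=dd^cF_i$ and $\omega=\sum\omega_i$. By Lemma~\ref{l:metric}(c), $E$ is a proper function with bounded gradient on $(X,\omega)$. So this K\"ahler manifold is complete, and by \eqref{e:gromov} its volume is finite. For $P\in S$ write $\omega_P=P(\omega_1,\dots,\omega_N)$. These forms are closed and bounded. For $c\in\calP$, the form $\omega_c$ is K\"ahler and uniformly equivalent to $\omega$.

\subsection{The module}

Let $H^j$ be the space of closed $L^2$-forms of degree $j$ on $X$ modulo the closure of $dC_c^\infty$. Let $M^k\subset H^{2k}$ consist of the classes of real, invariant, closed forms of type $(k,k)$. We let $x_i$ act by multiplication with $\omega_i$ and put $Q([\alpha],[\beta])=\int_X\alpha\wedge\beta$. Both operations are well defined and continuous. The space $M^0$ is spanned by the class $\one$ of the constant $1$, and Theorem~\ref{t:module}(a) is \eqref{e:gromov}.

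\begin{proposition}
$M$ is a Lefschetz module of degree $n$.
\end{proposition}

\begin{proof}
We use the twisted Hodge theory of \cite[Sections~5 and~6]{Wa}. Let $c_0,\dots,c_r\in\calP$ with $r\le n$, and put $e=n-r$ and $T=\omega_{c_1\cdots c_r}$. Let $\calA$ be the bundle of complex forms on $X$, and let $\calA_T$ be its quotient by the kernel of multiplication with $T$. By Theorem~\ref{t:timorin},
\begin{equation}\label{e:bundles}
\calA_T^j=\calA^j\ \text{ for }j\le e,\qquad T\colon\calA_T^j\xrightarrow{\ \sim\ }\calA^{j+2r}\ \text{ for }j\ge e.
\end{equation}
The same theorem gives a Lefschetz decomposition of $\calA_T$ with respect to $L=\omega_{c_0}\wedge\Cdot$. Define $\star$ by Weil's formula
\[
\star\frac{L^l\alpha}{l!}=(-1)^{j(j+1)/2}\,i^{p-q}\frac{L^{e-j-l}\alpha}{(e-j-l)!}
\]
for primitive $\alpha$ of type $(p,q)$, $j=p+q$. Then $\alpha\wedge\overline{\star\beta}\wedge T/\omega^n$ is a Hermitian metric on $\calA_T$, again by Theorem~\ref{t:timorin}. In $\omega$-unitary frames the forms $\omega_{c_i}$ range over a compact set of positive forms. Hence the identifications \eqref{e:bundles} and their inverses are uniformly bounded.

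Since $T$ is closed, $d=\partial+\overline\partial$ acts on sections of $\calA_T$, with formal adjoint $d^\dagger=-\star d\,\star$. The usual derivation of the K\"ahler identities \cite[Proposition~3.1.12]{Hy} uses only the Lefschetz decomposition, Weil's formula, and $[d,L]=0$, so it applies to $\calA_T$. Thus $\Delta=(d+d^\dagger)^2$ preserves types and commutes with $L$ and its adjoint.

Let $\calH_T$ be the space of distributional $L^2$-solutions of $\Delta\alpha=0$. By Theorem~\ref{t:chernoff}, applied to $d+d^\dagger$, these are exactly the $L^2$-solutions of $d\alpha=d^\dagger\alpha=0$. Orthogonal projection therefore identifies
\[
H_T^j=\{\text{closed $L^2$-sections of }\calA_T^j\}\big/\,\overline{dC_c^\infty}
\]
with $\calH_T^j$. This projection preserves type, reality, and invariance. The case $T=1$ shows that $M^k$ is closed in $H^{2k}$. Furthermore, $\calH_T$ is an $\mathfrak{sl}_2$-module, so $L\colon\calH_T^{e-1}\to\calH_T^{e+1}$ is bijective. From \eqref{e:bundles} we read off
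\[
H^j=H_T^j\ \ (j<e),\qquad H^e\hookrightarrow H_T^e,\qquad T\colon H_T^j\xrightarrow{\ \sim\ }H^{j+2r}\ \ (j>e).
\]

If $2k<n$, take $e=2k+1$. The composition
\[
H^{2k}=H_T^{2k}\xrightarrow{\ L\ }H_T^{2k+2}\xrightarrow{\ T\ }H^{2n-2k}
\]
is bijective, and each map matches the real invariant classes of diagonal type. This proves Definition~\ref{d:module}(a), which is trivial for $2k=n$.

For Definition~\ref{d:module}(b) take $e=2k$. Let $0\ne v\in M^k$ satisfy $c_0\cdots c_rv=0$, and let $\alpha\in\calH_T^{2k}$ represent its image in $H_T^{2k}$. Then $\alpha\neq0$, and $L\alpha$ is a harmonic representative of zero. So $L\alpha=0$ pointwise, and Theorem~\ref{t:timorin} gives
\[
(-1)^kQ(v,c_1\cdots c_rv)=(-1)^k\int_X\alpha\wedge\alpha\wedge T>0.\qedhere
\]
\end{proof}

\subsection{The relations}

Put $\Omega_i=dd^ch_i$, $\Omega=\sum\Omega_i$, and $\Omega_P=P(\Omega_1,\dots,\Omega_N)$. We first show that these currents satisfy every relation that the valuations do.

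\begin{lemma}\label{l:current}
If $P$ is homogeneous of degree $k\le n$ and $\phi_P=0$, then $\Omega_P=0$.
\end{lemma}

\begin{proof}
Let $q$ be a positive definite quadratic form and let $f\in C_c^\infty(\RR^n)$. For small $|\eps|$ the function $q_\eps=q+\eps f$ is convex. Let $K=\sum t_iK_i$ with $t_i\ge0$, and let $\calL$ denote the Legendre transform. Since $\calL(h_K+q_\eps)(y)=\min_{z\in K}\calL q_\eps(y-z)$,
\[
J(\eps,t):=\int_{\RR^n}e^{-\calL(h_K+q_\eps)}\,dy=\int_{\min\calL q_\eps}^\infty e^{-s}\vol\big(\{\calL q_\eps\le s\}+K\big)\,ds.
\]
As $\phi_P=0$, the function $J(\eps,\Cdot)$ belongs to the finite-dimensional space of polynomials of degree at most $n$ annihilated by $P(\partial_t)|_{t=0}$.

Let $u(y)$ be the unique maximizer of $\langle u,y\rangle-h_K(u)-q(u)$. By homogeneity the maximum equals $q(u(y))$. The function $\eps\mapsto\calL(h_K+q_\eps)(y)$ is $\|f\|_\infty$-Lipschitz, with derivative $-f(u(y))$ at $0$. The map $y\mapsto u(y)$ pushes Lebesgue measure forward to $\MA(h_K+q)$. Dominated convergence thus gives
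\[
\partial_\eps J(0,t)=\int_{\RR^n}fe^{-q}\,d\MA(h_K+q).
\]
This polynomial in $t$ is also annihilated by $P(\partial_t)|_{t=0}$. Since $f$ is arbitrary, $\Omega_P\wedge(dd^cq)^{n-k}=0$.

Let $W^j$ be the span of the constant forms $(dd^cq)^j$. By polarization it contains all $j$-fold products of forms $dd^cq'$ with $q'$ quadratic. It is spanned by the products $\bigwedge_{a=1}^jdd^c\langle e_a,u\rangle^2$ with $e_1,\dots,e_j$ orthonormal. The Euclidean Hodge star therefore maps $W^k$ to $W^{n-k}$, so the wedge pairing between these spaces is perfect. Smoothing the $h_i$ shows that $\Omega_P$ is a distribution with values in $W^k$. Hence $\Omega_P=0$.
\end{proof}

The next lemma is the reason for our choice of metric.

\begin{lemma}\label{l:trace}
Every invariant harmonic $L^2$-form $\eta$ on $(X,\omega)$ satisfies
\[
\int_X|\eta|\,(\omega+\Omega)^n<\infty.
\]
\end{lemma}

\begin{proof}
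Put $\mu=\MA(F)$, $\nu=\MA(F+h)$, and $\delta(u)=(\det\nabla^2F(u))^{1/2}$. Lift $\eta$ to $\CC^n$ and fix $u$. Make the same linear change of coordinates in the real and imaginary parts so that $\nabla^2F(u)$ becomes the identity. By Lemma~\ref{l:metric}(a), on the ball of radius $\varrho$ about $u$ the metric is uniformly positive and has uniformly bounded derivatives of each order. Also $\mu(U(u,\varrho))$ is comparable to $\delta(u)$. The interior elliptic estimate for the Hodge Laplacian and the invariance of $\eta$ give
\begin{equation}\label{e:mean}
|\eta(u)|^2\le\frac{\kappa}{\delta(u)}\int_{U(u,\varrho)}|\eta|^2\,d\mu.
\end{equation}

By Lemma~\ref{l:metric}(a) and (b), the convex function $F+h$ differs on $U(w,4\varrho)$ from an affine function by at most $\kappa$. Its subgradients on $U(w,2\varrho)$ thus lie in a ball of radius $\kappa$ for the norm dual to $|\Cdot|_w$. Consequently,
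\[
\nu(U(w,2\varrho))\le\kappa\,\delta(w).
\]
If $w\in U(u,\varrho)$, then $u\in U(w,2\varrho)$ and $\delta(w)\le2^n\delta(u)$. Integrating \eqref{e:mean} against $\nu$ and exchanging the integrals, we obtain $\int|\eta|^2d\nu\le\kappa\int|\eta|^2d\mu$. Since $\nu$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:module}]
Only (b) remains, and we may assume $1\le k=\deg P\le n$.

Suppose $\phi_P=0$. Let $\alpha$ be the $\omega$-harmonic representative of $P\one$ and let $\eta$ be its Hodge dual. Then $\|\alpha\|_{L^2}^2=\int_X\eta\wedge\omega_P$. The form $\eta$ is harmonic, closed, and of pure type, so $\partial\eta=\overline\partial\eta=0$.

Write $P(x)-P(y)=\sum_i(x_i-y_i)P_i(x,y)$, and let $\Theta_i$ be the current obtained from $P_i$ by substituting $\omega_j$ for $x_j$ and $\Omega_j$ for $y_j$. By Lemma~\ref{l:current},
\[
\omega_P=\omega_P-\Omega_P=\sum_idd^c\big((F_i-h_i)\Theta_i\big).
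\]
Choose a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$ the function $\chi_R=\chi(E/R)$ has compact support in $X$, and
\[
\int_X\chi_R\,\eta\wedge\omega_P=\sum_i\int_X(F_i-h_i)\,dd^c\chi_R\wedge\eta\wedge\Theta_i.
\]
The form $dd^c\chi_R$ is supported in $\{R\le E\le2R\}$. On this set $|dd^c\chi_R|\le\kappa/R$ and $|F_i-h_i|\le\kappa R$, by Lemma~\ref{l:metric}(c). Each monomial $\Theta$ of $\Theta_i$ is a positive current, so its mass is controlled by its trace $\Theta\wedge\omega^{n-k+1}\le(\omega+\Omega)^n$. Therefore
\[
\Big|\int_X\chi_R\,\eta\wedge\omega_P\Big|\le\kappa\int_{\{E\ge R\}}|\eta|\,(\omega+\Omega)^n,
\]
with $\kappa$ independent of $R$. By Lemma~\ref{l:trace} the right-hand side tends to zero as $R\to\infty$. Hence $\alpha=0$.

Conversely, suppose $P\one=0$. Let $A$ be of class $C^\infty_+$ with the origin in its interior. Composing $h_A$ with a smooth convex function that is constant on $(-\infty,1]$ and is the identity near $+\infty$, we get a smooth convex function $v$ equal to $h_A$ outside a compact set. The Hessian of $h_A$ annihilates $u$ and is $O(1/|u|)$. The Hessian of the radial function $F_N$ has tangential eigenvalues asymptotic to $1/|u|$. So $dd^cv$ is a bounded closed form, and \eqref{e:gromov} gives
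\[
(n-k)!\,\phi_P(A)=\int_X\omega_P\wedge(dd^cv)^{n-k}=0.
\]
By translation invariance and continuity, $\phi_P=0$.
\end{proof}

\section{Properties of Lefschetz modules}\label{s:norms}

In this section $M$ is any Lefschetz module of degree $e\le n$. The constants $\kappa$ depend only on $n$, and $\kappa_\eps$ only on $n$ and $\eps$. For linear forms, $c\le c'$ means that $c'-c$ has non-negative coefficients.

Fix $\ell\in\calP$. Call $p\in M^j$ primitive of length $\nu=e-2j\ge0$ if $\ell^{\nu+1}p=0$. By Definition~\ref{d:module}(a), every vector decomposes uniquely into terms $\ell^ip$ with $p$ primitive and $0\le i\le\nu$. Define
\begin{equation}\label{e:star}
\star\frac{\ell^ip}{i!}=(-1)^j\frac{\ell^{\nu-i}p}{(\nu-i)!},\qquad\langle v,w\rangle=Q(v,\star w).
\end{equation}
By Definition~\ref{d:module}(b) this is an inner product, for which the decomposition is orthogonal. We denote its norm by $\|v\|_{M,\ell}$, omitting subscripts when they are clear. The adjoint of $\ell$ is $\Lambda=\star\,\ell\,\star$, and
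\begin{equation}\label{e:sl2}
\Lambda\ell^ip=i(\nu-i+1)\ell^{i-1}p,\qquad[\Lambda,\ell]=e-2k\ \text{ on }M^k.
\end{equation}

For $c\in\calP$, the \emph{descent} of $M$ along $c$ is $M_c=M/\ker c$ with the form $Q_c(v,w)=Q(v,cw)$. For $2k\le e-1$, Definition~\ref{d:module}(a) shows that $M_c^k=M^k$ and that $c\colon M_c^{e-1-k}\to M^{e-k}$ is bijective. It follows that $M_c$ is a Lefschetz module of degree $e-1$; it is zero if $e=0$. Iterated descents are denoted by $M_{c_1,\dots,c_r}$, and we keep the same symbol for a vector and its image in a descent.

Let $a\colon M\to M_c$ be the quotient map and let $b\colon M_c\to M$ be induced by $c$. Both $ab$ and $ba$ are multiplication by $c$.

\begin{lemma}\label{l:identity}
The maps $a$ and $b$ have adjoints $a^\dagger=[\Lambda,b]$ and $b^\dagger=-[\Lambda,a]$. Consequently,
\[
[\Lambda,c]=a^\dagger a-bb^\dagger\ \text{ on }M,\qquad[\Lambda,c]=aa^\dagger-b^\dagger b\ \text{ on }M_c.
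\]
\end{lemma}

\begin{proof}
Since $Q_c(av,w)=Q(v,bw)$, we have $a^\dagger=\star\,b\,\star$ and $b^\dagger=\star\,a\,\star$. Let $f$ be $a$ or $b$, and let $p$ be primitive of degree $j$ and length $\nu$ in its domain. Then $fp$ has degree $j'=j$ if $f=a$, and $j'=j+1$ if $f=b$. As $\ell^{\nu+1}fp=0$, the decomposition of $fp$ has the form $p'+\ell p''$, with $p'$ and $p''$ primitive of lengths $\nu-1$ and $\nu+1$. Here $p'=0$ if $\nu=0$. From \eqref{e:sl2} and \eqref{e:star} we compute
\begin{align*}
[\Lambda,f]\,\ell^ip&=-i\,\ell^{i-1}p'+(\nu-i+1)\,\ell^ip'',\\
\star f\star\ell^ip&=(-1)^{j+j'}\big(i\,\ell^{i-1}p'-(\nu-i+1)\,\ell^ip''\big).
\end{align*}
This proves the first assertion. The second follows by expanding $[\Lambda,ba]$ and $[\Lambda,ab]$.
\end{proof}

\begin{lemma}\label{l:bounded}
If $c\in\calP$ and $c\le\lambda\ell$, then for all $v\in M$
\[
\|v\|_{M_c}\le\kappa\lambda^{1/2}\|v\|_M,\qquad\|cv\|_M\le\kappa\lambda^{1/2}\|v\|_{M_c}.
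\]
Moreover, $\|xv\|\le\kappa\|v\|$ for every linear form $x$ with $0\le x\le\ell$.
\end{lemma}

\begin{proof}
Replacing $c$ by $tc$ multiplies the norms of $a$ and $b$ by $t^{1/2}$. It therefore suffices to bound $a$ and $b$ when $c$ and $\ell-c$ both lie in $\calP$. We argue by induction on $k$, simultaneously for all such $M$, $\ell$, and $c$.

Suppose that $\|bw\|^2\le\beta\|w\|^2$ for $w\in M_c^{k-1}$, for all these data. For $k=0$ this holds with $\beta=0$. Lemma~\ref{l:identity} gives $[\Lambda,c]\ge-\beta$ on $M^k$. The same bound holds for $\ell-c$, so $[\Lambda,c]\le n+\beta$ on $M^k$ by \eqref{e:sl2}. Hence $a^\dagger a\le n+2\beta$ on $M^k$. The lower bound $[\Lambda,c]\ge-\beta$ also holds on $M_c^k$, and there we get
\[
b^\dagger b=aa^\dagger-[\Lambda,c]\le n+3\beta.
\]
This completes the induction. For the last assertion write $x=(x+\ell)-\ell$.
\end{proof}

The next lemma is a quantitative form of the descent lemma. It is uniform as the $c_i$ approach the boundary of $\calP$.

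\begin{lemma}\label{l:descent}
Let $c_1,\dots,c_r\in\calP$ satisfy $c_i\le\lambda\ell$. For all $\eps>0$ and $v\in M$,
\[
\|v\|_{M_{c_1,\dots,c_r}}\le\eps\lambda^{r/2}\|v\|_M+\kappa_\eps\lambda^{-r/2}\|c_1\cdots c_rv\|_M.
\]
\end{lemma}

\begin{proof}
We may assume $1\le r\le e$ and, by scaling, $\lambda=1$. First let $r=1$ and $c=c_1$. We use induction on $e$, the statement being trivial for $e=0$. Put $w=av$. Lemma~\ref{l:identity}, applied to $M$ and then to $M_c$, gives
\[
\|a^\dagger w\|^2=\|bw\|^2+\langle[\Lambda,c]w,w\rangle\le\|cv\|_M^2+\|w\|_{M_{c,c}}^2.
\]
By the induction hypothesis and Lemma~\ref{l:bounded},
\[
\|w\|_{M_{c,c}}\le\eps\|w\|_{M_c}+\kappa_\eps\|cw\|_{M_c}\le\kappa\eps\|v\|_M+\kappa_\eps\|cv\|_M.
\]
Thus
\[
\|w\|_{M_c}^2=\langle v,a^\dagger w\rangle\le\kappa\eps\|v\|_M^2+\kappa_\eps\|v\|_M\|cv\|_M.
\]
Since $\eps$ is arbitrary, the case $r=1$ follows from Young's inequality.

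For $r>1$, put $M'=M_{c_1,\dots,c_{r-1}}$. The case $r=1$, induction on $r$, and Lemma~\ref{l:bounded} give
\begin{align*}
\|v\|_{M'_{c_r}}&\le\eps\|v\|_{M'}+\kappa_\eps\|c_rv\|_{M'}\\
&\le\kappa\eps\|v\|_M+\kappa_\eps\big(\kappa\eps'\|v\|_M+\kappa_{\eps'}\|c_1\cdots c_rv\|_M\big).
\end{align*}
Now choose first $\eps$ and then $\eps'$ small.
\end{proof}

\begin{lemma}\label{l:variation}
For $c\in\calP$ and $v\in M$,
\[
\frac d{ds}\Big|_{s=0}\|v\|^2_{M,\ell+sc}=\langle[\Lambda,c]v,v\rangle\le\|v\|^2_{M_c,\ell}.
\]
\end{lemma}

\begin{proof}
If $L$ is a bounded operator of degree one on the Banach space $M$ that is close to $\ell$, then the maps $L^{e-2k}\colon M^k\to M^{e-k}$ are invertible. So \eqref{e:star} defines an operator $\star_L$. It is obtained from $L$ and the inverses of these maps by finitely many sums and compositions, and hence depends smoothly on $L$.

The operator $Z=[\Lambda,c]$ is bounded, of degree zero, and $Q$-antisymmetric. By \eqref{e:sl2}, $[\ell,Z]=[[\ell,\Lambda],c]=2c$. Thus $G_s=\exp(sZ/2)$ preserves $Q$, and $G_s^{-1}\ell G_s=\ell+sc+O(s^2)$. It follows that $\star_{\ell+sc}=G_s^{-1}\star_\ell G_s+O(s^2)$, whence
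\[
\|v\|_{M,\ell+sc}^2=\|G_sv\|_{M,\ell}^2+O(s^2).
\]
Differentiating gives the equality. The inequality follows from Lemma~\ref{l:identity}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Let $C_0$ have non-empty interior, let $C_1,\dots,C_r$ be arbitrary convex bodies with $0\le r\le n$, and put $e=n-r$. If $V(C_0[e],C_1,\dots,C_r)=0$, then $\psi_1*\dots*\psi_r=0$ by monotonicity of the mixed volume, and the assertions about valuations proved below are trivial. We therefore assume
\begin{equation}\label{e:big}
V(C_0[e],C_1,\dots,C_r)>0.
\end{equation}

Suppose finitely many further bodies are given, namely those occurring in a valuation $\phi$. For each of them with $A\preceq C_0$, choose $A'$ such that $A+A'$ is a dilate of $C_0$. Form a list $K_1,\dots,K_N$, with $K_N=D^n$, that contains all the bodies mentioned so far, repetitions being allowed. Let $I$ index $C_0$ and the pairs $A,A'$. Then $\sum_{i\in I}K_i$ is a dilate of $C_0$. Let $c_1,\dots,c_r$ be the variables corresponding to $C_1,\dots,C_r$, and put
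\[
c_0=\sum_{i\in I}x_i,\qquad g=\sum_{i=1}^Nx_i,\qquad\gamma=c_1\cdots c_r,\qquad\ell_s=c_0+sg\quad(0<s\le1).
\]
Thus $\phi_{c_i}$ is a positive multiple of $\psi_i$ for $0\le i\le r$. We have $g\le s^{-1}\ell_s$, and $x_i\le\ell_s$ for $i\in I$.

Let $M$ be the module of Theorem~\ref{t:module}. For $t\in\{1,\frac12,\frac13,\dots\}$, let $M(j,t)$ be obtained from $M$ by descending along $c_1+tg,\dots,c_r+tg$ and then $j$ times along $g$. It has degree $e-j$ and vanishes for $j>e$. For homogeneous $R\in S$ define
\[
|R|_{j,s}=\limsup_{t\to0}\|R\one\|_{M(j,t),\ell_s}.
\]
By Lemma~\ref{l:bounded} this is a finite seminorm in each degree. Call $R$ \emph{admissible} if each of its monomials contains at most one factor $x_i$ with $i\notin I$, counted with multiplicity. From now on the constants may depend on the bodies and on the polynomials, but not on $s$ or $t$.

\begin{lemma}\label{l:semi}
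The seminorms have the following properties.
\begin{enumerate}
\item If $\phi_{\gamma R}=0$, then $|R|_{0,s}=0$ for all $s$. If $|R|_{0,1}=0$, then $\phi_{\gamma R}=0$.
\item $|gR|_{j,s}\le\kappa s^{-1/2}|R|_{j+1,s}$.
\item $|R|_{j,s}\le\eps s^{-j/2}|R|_{0,s}+\kappa_\eps s^{j/2}|g^jR|_{0,s}$.
\item If $R$ is admissible, then $|R|_{j,s}\le\kappa$.
\item If $R$ is admissible and $0<s'<s$, then $|R|_{j,s}^2\le|R|_{j,s'}^2+\int_{s'}^s|R|_{j+1,\tau}^2\,d\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma_t=\prod_{i=1}^r(c_i+tg)$. For fixed $s$, the vectors $\gamma_tR\one$ converge to $\gamma R\one$ in $\|\Cdot\|_{M,\ell_s}$, and $c_i+tg\le2s^{-1}\ell_s$. If $\phi_{\gamma R}=0$, then $\gamma R\one=0$ by Theorem~\ref{t:module}(b), and Lemma~\ref{l:descent} gives $|R|_{0,s}=0$. Conversely, by Lemma~\ref{l:bounded},
\[
\|\gamma_tR\one\|_{M,\ell_1}\le\kappa\|R\one\|_{M(0,t),\ell_1}.
\]
So $|R|_{0,1}=0$ implies $\gamma R\one=0$, and hence $\phi_{\gamma R}=0$. This proves (a). Items (b) and (c) are Lemmas~\ref{l:bounded} and~\ref{l:descent} with $\lambda=1/s$.

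For (d) we bound $\|R\one\|_{M(j,t),\ell_s}$ uniformly in $s$ and $t$. The variables $x_i$ with $i\in I$ act with uniformly bounded norm, by Lemma~\ref{l:bounded}. It remains to bound $\one$ and $x\one$ for an arbitrary variable $x$. Let $f=e-j\ge0$. For $R'$ of degree $f$ write $[R']=\phi_{R'g^j\gamma_t}$, which is the pairing of $\one$ with $R'\one$ in $M(j,t)$. These numbers are linear combinations of finitely many mixed volumes, and
\[
[\ell_s^f]\ge\phi_{c_0^e\gamma}>0
\]
by \eqref{e:big}. We have $\|\one\|^2=[\ell_s^f]/f!$, and $x\one=0$ if $f=0$. For $f\ge1$, the primitive part of $x\one$ is $(x-\lambda\ell_s)\one$, where $\lambda=[x\ell_s^{f-1}]/[\ell_s^f]$ is bounded. Hence
\[
\|x\one\|^2=\frac{\lambda^2[\ell_s^f]}{(f-1)!}-\frac{[(x-\lambda\ell_s)^2\ell_s^{f-2}]}{(f-2)!}\le\kappa,
\]
the second term being absent for $f=1$.

For (e), integrate Lemma~\ref{l:variation} in $M(j,t)$ with $c=g$. Then apply the reverse Fatou lemma, which the uniform bound just proved permits.
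\end{proof}

The following proposition yields both the injectivity and the equality case.

\begin{proposition}\label{p:vanish}
Let $P$ be a homogeneous polynomial in the variables $x_i$, $i\in I$. If $|P|_{0,s}\to0$ as $s\to0$, then $\phi_{\gamma P}=0$.
\end{proposition}

\begin{proof}
All item labels refer to Lemma~\ref{l:semi}. We show by induction that $|P|_{j,s}\to0$ as $s\to0$, for every $j$. Let $j\ge1$ and assume this for all smaller indices. Letting $s'\to0$ in (e) gives
\begin{equation}\label{e:iterate}
|P|_{i,s}^2\le\int_0^s|P|_{i+1,\tau}^2\,d\tau
\end{equation}
for $i<j$. Together with (d), this yields $|P|_{0,s}\le\kappa s^{j/2}$. On the other hand, $gP$ is admissible, so (b) and (d) give
\[
|g^jP|_{0,s}\le\kappa s^{-(j-1)/2}|gP|_{j-1,s}\le\kappa s^{-(j-1)/2}.
\]
By (c), $|P|_{j,s}\le\kappa\eps+\kappa_\eps s^{1/2}$ for every $\eps>0$. This completes the induction.

Thus \eqref{e:iterate} holds for all $i$. Since $|P|_{e+1,s}=0$, descending induction on $i$ gives $|P|_{0,s}=0$ for all $s$. Now apply (a).
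\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By treating real and imaginary parts separately, we may assume that $\phi$ is real. Write $\phi=\phi_P$ with $P$ homogeneous of degree $k$. If $\phi\in\calM^k(C_0)$, we can take $P$ to involve only the variables $x_i$, $i\in I$. In the situation of (c) we can take $P$ admissible.

Suppose that $\phi*\psi_0*\dots*\psi_r=0$. Then $|c_0P|_{0,s}=0$ by Lemma~\ref{l:semi}(a). Items (b) and (d) of that lemma give
\begin{equation}\label{e:almost}
|\ell_sP|_{0,s}\le s\,|gP|_{0,s}\le\kappa s^{1/2}|P|_{1,s}\le\kappa s^{1/2}.
\end{equation}

To prove (b) and (c), take $r=m$, so that $e=2k$. In a Lefschetz module of degree $2k$, decompose a vector of degree $k$ as $v=\sum_i\ell^ip_i$, with $p_i$ primitive of length $2i$. By \eqref{e:star} and \eqref{e:sl2},
\[
(-1)^kQ(v,v)=\sum_i(-1)^i\|\ell^ip_i\|^2,\qquad\|\ell v\|^2=\sum_ii(i+1)\|\ell^ip_i\|^2.
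\]
Hence $\|v\|^2\le(-1)^kQ(v,v)+\|\ell v\|^2$. Apply this to $P\one\in M(0,t)$ and $\ell=\ell_s$, and let $t\to0$. Theorem~\ref{t:module}(a) and \eqref{e:almost} give
\[
|P|_{0,s}^2\le(-1)^k\phi_{\gamma P^2}+\kappa s.
\]
Letting $s\to0$ proves the inequality in (b) and (c). If equality holds in (b), then $|P|_{0,s}\to0$, and Proposition~\ref{p:vanish} shows that $\phi*\psi_1*\dots*\psi_m=0$. The converse is immediate.

To prove (a), take $r<n-2k$, so that $e>2k$. By \eqref{e:sl2}, vectors of degree $k$ in $M(0,t)$ satisfy
\[
\|\ell_sv\|^2=\|\Lambda v\|^2+(e-2k)\|v\|^2\ge\|v\|^2.
\]
So \eqref{e:almost} gives $|P|_{0,s}\to0$. By Proposition~\ref{p:vanish}, for $\phi\in\calM^k(C_0)$ we obtain the implication
\[
\phi*\psi_0*\psi_1*\dots*\psi_r=0\quad\Longrightarrow\quad\phi*\psi_1*\dots*\psi_r=0.
\]
Under the hypothesis of (a), each of $C_1,\dots,C_m$ can in turn play the role of $C_0$. Removing the factors one at a time leaves $\phi=0$.
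\end{proof}

Corollary~\ref{c:smooth} follows from Theorem~\ref{t:main} and \eqref{e:smooth}.

\section{Proof of Theorem~\ref{t:product}}\label{s:product}

We follow the reduction in \cite[Section~4]{KW}. Let $\Pi\calC_i$ be the mixed projection body of $\calC_i$. Its support function at a unit vector $u$ is the mixed volume of the projections of the bodies in $\calC_i$ to $u^\perp$. It is continuous and Minkowski linear in each body. In particular, $D^n\preceq\Pi\calC_i$ if the bodies in $\calC_i$ have $C^{1,1}$ boundary. Put $\upsilon_i=\frac12V(\Cdot[n-1],\Pi\calC_i)$.

For centrally symmetric bodies of class $C^\infty_+$ one has $\FF\psi_i=\upsilon_i$ \cite[Lemma~4.2]{KW}. For $\phi\in\Val_k^\infty$ and $\zeta\in\Val^\infty_{n-k-r}$ it follows that
\begin{equation}\label{e:weak}
\zeta\cdot\phi\cdot\psi_{i_1}\cdots\psi_{i_r}=(\FF\zeta*\FF\phi*\upsilon_{i_1}*\dots*\upsilon_{i_r})\vol.
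\end{equation}
By \eqref{e:smooth}, the coefficient on the right is a finite combination of mixed volumes, and so is continuous in the bodies. Hence the left-hand side extends uniquely and continuously to all centrally symmetric bodies. We define $\phi\cdot\psi_{i_1}\cdots\psi_{i_r}$ as the resulting linear functional of $\zeta$. In the smooth case this functional determines the usual product, by Poincar\'e duality \cite{Al}. For $k+r=n$ we identify it with its value at $\zeta=1$, a multiple of $\vol$.

\begin{proof}[Proof of Theorem~\ref{t:product}]
Taking $\FF\zeta=V(\Cdot[k+r],A[n-k-r])$ in \eqref{e:weak}, with $A$ of class $C^\infty_+$, we see that $\phi\cdot\psi_{i_1}\cdots\psi_{i_r}=0$ if and only if $\FF\phi*\upsilon_{i_1}*\dots*\upsilon_{i_r}=0$. By \eqref{e:conj},
\[
\overline{\sigma\phi}\cdot\phi\cdot\psi_1\cdots\psi_m=(-1)^k\big(\overline{\FF\phi}*\FF\phi*\upsilon_1*\dots*\upsilon_m\big)\vol.
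\]
In view of \eqref{e:smooth}, both assertions follow from Theorem~\ref{t:main} applied to $\FF\phi$ and the bodies $\Pi\calC_i$.
\end{proof}

\section{Consequences for mixed volumes}\label{s:geom}

Written out in terms of mixed volumes, Theorem~\ref{t:main} gives the following inequalities.

\begin{corollary}
Let $1\le k\le n/2$, let $\calC$ be an $(n-2k)$-tuple of convex bodies, and let $C_0$ have non-empty interior. Let $\calA_1,\dots,\calA_q$ be $k$-tuples of convex bodies, each containing at most one entry that does not satisfy $A\preceq C_0$. If $z_1,\dots,z_q\in\RR$ and
\[
\sum_iz_iV(\calA_i,C_0,\calC,K[k-1])=0
\]
for all convex bodies $K$, then
\[
(-1)^k\sum_{i,j}z_iz_jV(\calA_i,\calA_j,\calC)\ge0.
\]
If all entries of the $\calA_i$ satisfy $A\preceq C_0$, then equality holds if and only if $\sum_iz_iV(\calA_i,\calC,K[k])=0$ for all convex bodies $K$.
\end{corollary}

The injective Lefschetz theorem restricts the linear relations among the mixed volumes of any finite family.

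\begin{corollary}
Let $K_1,\dots,K_N$ be convex bodies whose sum has non-empty interior. Let $d_k$ be the dimension of the span of the valuations $V(\Cdot[n-k],K_{i_1},\dots,K_{i_k})$. Then $d_k\le d_l$ whenever $k\le l\le n-k$.
\end{corollary}

\begin{proof}
Put $C=\sum K_i$ and $\psi=V(\Cdot[n-1],C)$. The $k$-th span lies in $\calM^k(C)$, and convolution with $\psi^{*(l-k)}$ maps it to the $l$-th span. This map is injective because convolution with $\psi^{*(n-2k)}$ is.
\end{proof}

If the $K_i$ are segments, then $d_k$ is the number of $k$-dimensional subspaces spanned by their directions. Indeed, tuples spanning the same subspace give proportional valuations, while for different subspaces the currents of Lemma~\ref{l:current} are carried by the different orthogonal complements. In this case the corollary is the theorem of Huh and Wang \cite{HW} for real vector configurations.

We close with a variant of van Handel's counterexample \cite{vH}, which shows that the summand conditions in Theorem~\ref{t:main} are needed.

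\begin{example}\label{e:sharp}
Let $C\subset\RR^4$ be a polytope with non-empty interior and put $\psi=V(\Cdot[3],C)$. Let $f\ne0$ be a smooth real function on $S^3$ with mean zero, supported in the interior of the normal cone of a vertex. We regard $f$ as a difference of support functions. Since $h_C$ is linear near the support of $f$, every mixed area measure involving $C$ vanishes there. Thus $V(f,C,K,K')=0$ for all convex bodies $K$ and $K'$.

The non-zero smooth valuation $V(\Cdot[3],f)$ is therefore annihilated by $\psi$, so (a) fails on $\calM^1$. Likewise $\phi=V(\Cdot[2],f,D^4)$ satisfies $\phi*\psi=0$. However, $\phi*\phi$ is a positive multiple of $V(f,f,D^4,D^4)$, which is negative because $f$ has mean zero and is not linear. Hence (c) fails if two bodies in a term are unrestricted.
\end{example}

\begin{thebibliography}{99}
\bibitem{Al} S.~Alesker, \emph{The multiplicative structure on continuous polynomial valuations}, Geom. Funct. Anal. 14 (2004).
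\bibitem{AlF} S.~Alesker, \emph{A Fourier-type transform on translation-invariant valuations on convex sets}, Israel J. Math. 181 (2011).
\bibitem{AHL} O.~Amini, J.~Huh, and M.~Larson, \emph{A decomposition theorem for Lefschetz modules}, arXiv:2511.02026.
\bibitem{BT} E.~Bedford and B.A.~Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{BF} A.~Bernig and J.H.G.~Fu, \emph{Convolution of convex valuations}, Geom. Dedicata 123 (2006).
\bibitem{BKW} A.~Bernig, J.~Kotrbat\'y, and T.~Wannerer, \emph{Hard Lefschetz theorem and Hodge-Riemann relations for convex valuations}, arXiv:2312.12294.
\bibitem{Bo} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. 12 (1974).
\bibitem{BO} L.~Brauner and O.~Ortega-Moreno, \emph{Hyperbolicity beyond convexity in the Alexandrov-Fenchel inequality}, arXiv:2610.08746.
\bibitem{BE} S.~Bubeck and R.~Eldan, \emph{The entropic barrier: exponential families, log-concave geometry, and self-concordance}, Math. Oper. Res. 44 (2019).
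\bibitem{Ca} E.~Cattani, \emph{Mixed Lefschetz theorems and Hodge-Riemann bilinear relations}, arXiv:0707.1352.
\bibitem{CKS} E.~Cattani, A.~Kaplan, and W.~Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).
\bibitem{Ch} P.R.~Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973).
\bibitem{DX} N.-B.~Dang and J.~Xiao, \emph{Positivity of valuations on convex bodies and invariant valuations by linear actions}, J. Geom. Anal. 31 (2021).
\bibitem{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{The mixed Hodge-Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal. 16 (2006).
\bibitem{Gr} M.~Gromov, \emph{Convex sets and K\"ahler manifolds}, in: Advances in Differential Geometry and Topology, World Scientific, 1990.
\bibitem{Hu} J.~Hu, \emph{On the kernels of Lefschetz operators}, arXiv:2610.12091.
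\bibitem{HW} J.~Huh and B.~Wang, \emph{Enumeration of points, lines, planes, etc.}, Acta Math. 218 (2017).
\bibitem{Hy} D.~Huybrechts, \emph{Complex Geometry: An Introduction}, Springer, 2005.
\bibitem{KV} A.T.~Kalai and S.~Vempala, \emph{Simulated annealing for convex optimization}, Math. Oper. Res. 31 (2006).
\bibitem{Ka} K.~Karu, \emph{Hard Lefschetz theorem for nonrational polytopes}, Invent. Math. 157 (2004).
\bibitem{Kn} J.~Knoerr, \emph{Smooth valuations on convex bodies and finite linear combinations of mixed volumes}, Proc. Lond. Math. Soc. (2024).
\bibitem{Ko} J.~Kotrbat\'y, \emph{On Hodge-Riemann relations for translation-invariant valuations}, arXiv:2009.00310.
\bibitem{KW} J.~Kotrbat\'y and T.~Wannerer, \emph{On mixed Hodge-Riemann relations for translation-invariant valuations and Aleksandrov-Fenchel inequalities}, arXiv:2011.10248.
\bibitem{KW2} J.~Kotrbat\'y and T.~Wannerer, \emph{From harmonic analysis of translation-invariant valuations to geometric inequalities for convex bodies}, arXiv:2202.10116.
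\bibitem{LZ} E.~Li and W.~Zheng, \emph{Hodge-Riemann relations for nef bundles}, arXiv:2610.37650.
\bibitem{Mc} P.~McMullen, \emph{On simple polytopes}, Invent. Math. 113 (1993).
\bibitem{Sd} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{Sr} R.~Schneider, \emph{Convex Bodies: The Brunn-Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.
\bibitem{Ti} V.A.~Timorin, \emph{Mixed Hodge-Riemann bilinear relations in a linear context}, Funct. Anal. Appl. 32 (1998).
\bibitem{vH} R.~van Handel, \emph{Shephard's inequalities, Hodge-Riemann relations, and a conjecture of Fedotov}, arXiv:2109.05169.
\bibitem{Wa} X.~Wang, \emph{A remark on the Alexandrov-Fenchel inequality}, arXiv:1705.09933.
\bibitem{Wr} T.~Wannerer, \emph{An intersection product for the polytope algebra}, arXiv:2504.16678.
\bibitem{XZ} G.~Xiong and D.~Zou, \emph{The equality cases of the Aleksandrov-Fenchel inequality}, arXiv:2612.11359.
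\end{thebibliography}

\end{document}
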